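# Global weak solutions for infinitely extensible dumbbells, and the limit of zero centre-of-mass diffusion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Navier–Stokes–Fokker–Planck system for dilute polymers on the torus in dimension $d=2,3$, with the full (non-corotational) drag and no centre-of-mass diffusion. We prove global existence of weak solutions, for large data of finite energy, for infinitely extensible springs whose convex potential grows like $|m|^p$ with $p>d$. In the plane this covers every power above the Hookean one. The energy does not control the stress of these models in $L^2$. We also prove that weak solutions of the diffusive FENE model converge, along subsequences, to weak solutions of the non-diffusive model.

## 1. Introduction

Let $d\in\{2,3\}$, $\mathbb T^d=\mathbb R^d/\mathbb Z^d$, $\nu>0$ and $\kappa\ge0$. The unknowns are a velocity $u(t,x)$ and probability measures $\mu(t,x;dm)$ on a configuration domain $D\subset\mathbb R^d$. Write $\langle F\rangle=\int F(m)\,\mu(t,x;dm)$ and $(\nabla u)_{ij}=\partial_ju_i$. For a spring potential $U$ put
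$$g=\nabla U\otimes m,\qquad h=|\nabla U|^2-\Delta U,\qquad \tau=\langle g\rangle,\qquad E=\langle U\rangle .$$
With the remaining physical constants set to one, the system is
$$\begin{aligned}&\partial_tu+u\cdot\nabla u-\nu\Delta u+\nabla\pi=\operatorname{div}\tau,\qquad \operatorname{div}u=0,\\ &\partial_t\mu+u\cdot\nabla_x\mu+\operatorname{div}_m\big[(\nabla u\,m-\nabla U)\mu\big]=\Delta_m\mu+\kappa\Delta_x\mu .\end{aligned}\tag{1}$$

We treat two classes of springs.

- **(P)** $D=\mathbb R^d$, $U\in C^2$ is convex, $U\ge0=U(0)$, and for some $p>d$,
$$U(m)\ge c|m|^p-C,\qquad |\nabla^2U(m)|\le C(1+|m|)^{p-2}.$$
Put $r=2-2/p$. Examples are $|m|^p$, and potentials that are exactly Hookean on an arbitrarily large ball.
- **(F)** (FENE) $D$ is the unit ball and $U=-k\log(1-|m|^2)$ with $k>1$. Put $r=2$.

### Previous results

For $\kappa>0$, Barrett and Süli constructed global weak solutions for FENE springs with $k>1$ [3] and for superquadratic potentials [4]. La [13] proved global well-posedness for $d=2$ and $U=|m|^p$, $p\ge2$.

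For $\kappa=0$, Lions and Masmoudi [15] treated corotational dumbbells. For the full drag the best result is Masmoudi's theorem [16], which gives global weak solutions for FENE springs with any $k>0$. It assumes finite entropy and an extra "$\log^2$" bound on the data, and it relies on $\tau\in L^2_{t,x}$. The related macroscopic results [6, 17] also have a square-integrable stress. Peng [18] recently proved compactness for a FENE model by a Lagrangian method, assuming that the viscous dissipation has no defect.

To my knowledge, two problems have remained open.

1. *Infinitely extensible springs with $\kappa=0$.* Local solutions [10, 19] and near-equilibrium solutions [14] are known, but global solutions for general large data are not. In case (P) the energy gives only $\tau\in L^r_{t,x}$ with $r<2$, so it does not make $\tau:\nabla u$ integrable.
2. *The limit $\kappa\to0$.* This is open even for FENE springs. Dębiec and Süli [9, §1] record that it is not known whether diffusive weak solutions converge "in any sense" to non-diffusive ones.

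### Definitions and results

In both cases, for all $m\in D$ and $\lambda\ge0$,
$$|g|^r+U^r+|m|^2\le C(1+|\nabla U|^2),\qquad c|\nabla U|^2-C\le h\le|\nabla U|^2,\tag{2}$$
$$\lambda|g|\le C_0\lambda U+\tfrac12h+C_0(1+\lambda^2).\tag{3}$$
For (P), use $|\nabla U|\ge U/|m|$ and $|g|\le C(1+U)$. For (F), use Young's inequality and
$$h=\frac{4k(k-1)|m|^2}{(1-|m|^2)^2}-\frac{2kd}{1-|m|^2}.$$

Fix *data of finite energy*: a divergence-free $u_0\in L^2$, and a measurable family of probability measures $\mu_0(x;\cdot)$ on $D$ with $U_0:=\int U\,d\mu_0\in L^1(\mathbb T^d)$. Put $e_0=\frac12|u_0|^2+U_0$ and $\Omega_T=(0,T)\times\mathbb T^d$. The symbol $\iint$ without differentials denotes integration over $\Omega_T$.

A *weak solution* on $(0,T)$ satisfies
$$\operatorname*{ess\,sup}_{t<T}\int(|u|^2+E)\,dx+\iint\big(|\nabla u|^2+\langle|\nabla U|^2\rangle\big)<\infty\tag{4}$$
and solves (1), with these data, in distributions. The second equation is tested with $C_c^\infty([0,T)\times\mathbb T^d\times\mathbb R^d)$. In case (F) this encodes the no-flux condition. The pressure is $\pi=\pi_1+\pi_2$, where both parts have mean zero and
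$$-\Delta\pi_1=\operatorname{div}\operatorname{div}(u\otimes u),\qquad\Delta\pi_2=\operatorname{div}\operatorname{div}\tau.$$

Put $e=\frac12|u|^2+E$ and $S=\nu\nabla u+\tau-\pi I$. A weak solution is *suitable* if, for all $0\le\varphi\in C_c^\infty([0,T)\times\mathbb T^d)$,
$$\iint\varphi\,(\nu|\nabla u|^2+\langle h\rangle)\le\mathcal L(\varphi):=\int\varphi(0)e_0+\iint\big[e(\partial_t\varphi+u\cdot\nabla\varphi)-u\cdot S\nabla\varphi+\kappa E\Delta\varphi\big].\tag{5}$$

**Theorem 1.** *Assume (P) or (F). For all data of finite energy and every $\kappa\ge0$, in particular for $\kappa=0$, system (1) has a global suitable weak solution.*

*Suppose also that $\kappa=0$ and $\mu_0=\psi_0\,dm$ with $\int\psi_0\log\psi_0\,dm\,dx<\infty$. Then $\mu=\psi\,dm$, and the free energy $\mathcal F=\frac12\|u\|_2^2+\int\psi(\log\psi+U)\,dm\,dx$ satisfies, for a.e. $t$,*
$$\mathcal F(t)+\int_0^t\!\!\int\Big(\nu|\nabla u|^2+\int_D\frac{|\nabla_m\psi+\psi\nabla U|^2}{\psi}\,dm\Big)dx\,ds\le\mathcal F(0).$$

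**Theorem 2.** *Let $(u_n,\mu_n)$ be weak solutions on $(0,T)$ with data $(u_0,\mu_0)$ and diffusivities $0\le\kappa_n\to0$, with (4) bounded uniformly in $n$. Assume either (F), or (P) and that the solutions are suitable. Then a subsequence converges to a weak solution $(u,\mu)$ with $\kappa=0$. On $\Omega_T$ the convergence is strong:*

- *$u_n\to u$ in $L^3$, and $\nabla u_n\to\nabla u$ in $L^\sigma$ for $\sigma<2$;*
- *$\tau_n\to\tau$ in $L^\sigma$ for $\sigma<r$, and $\langle F\rangle_n\to\langle F\rangle$ in $L^2$ for $F\in C_b(D)$.*

The uniform bound is automatic for suitable solutions. In case (F) it also follows from the free-energy inequality, by Hardy's inequality for $k>1$ (see [16]).

Thus, on the torus, Theorem 1 solves the first problem for class (P), and Theorem 2 solves the second. For $k>1$, Theorem 1 also removes the $\log^2$ assumption, as asked in [16], and needs no entropy assumption. We do not treat Hookean springs, the range $2<p\le3$ when $d=3$, or domains with boundary.

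### Method

We start from La's idea [13]. He treats $\mu$ as a measure controlled through its moments, exploits the sign of the restoring force, uses the moment energy $e$, and proves that the stress depends Lipschitz-continuously on the flow. He closes these estimates with the term $\kappa\Delta_x$. We instead apply such estimates along single trajectories, where no regularity in $x$ is needed.

Oscillations of an approximating sequence produce, on each limiting trajectory, a probability law for the *history* of the velocity gradient. We show that this law satisfies an energy inequality (§§5–6), and that only a Dirac mass can do so (Lemma 2).

### Exponents

Let $\theta=r/2\in(\frac12,1]$. Choose $r_1\in(1,r)$ so close to $r$ that
$$\frac1q:=1-\theta+\frac\theta{r_1}<\frac12+\frac1d .\tag{6}$$
In case (P), $1/q\to\frac12+\frac1p$ as $r_1\to r$. This is the only place where we need $p>d$ rather than $p>2$.

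On any probability space, $\|f\|_q\le\|f\|_1^{1-\theta}\|f\|_{r_1}^\theta$. Hence (2) and (4) bound $E$, $\tau$ and $\pi_2$ in $L^r(\Omega_T)\cap L^2_tL^q_x$. By (6), $H^1$ embeds compactly in $L^{q'}$. Also $u\in L^{10/3}(\Omega_T)$. So every term of (5) is integrable.

## 2. One dumbbell

Let $H=L^2(0,T;\mathbb R^{d\times d})$, with norm $\|\cdot\|$. Fix $a\in\mathbb T^d$ with $U_0(a)<\infty$. For $B\in H$, let $m^B$ solve
$$dm=(B(t)m-\nabla U(m))\,dt+\sqrt2\,dW,\qquad m(0)\sim\mu_0(a;\cdot),$$
where the Brownian motion $W$ is independent of $m(0)$. We use the same $m(0)$ and $W$ for all $B$. Write $F^B(t)=\mathbb E\,F(m^B(t))$, suppressing $a$. For Borel $F$ this is measurable in $(t,a,B)$.

**Lemma 1.**

(i) *The process $m^B$ stays in $D$. Moreover $g^B\in H$, the function $U^B$ is absolutely continuous, and*
$$(U^B)'+h^B=B:g^B,\qquad \sup_tU^B+\int_0^T(|\nabla U|^2)^B\,dt\le C(\|B\|)\,(1+U_0(a)).\tag{7}$$

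(ii) *If $B_j\rightharpoonup B$ in $H$, then almost surely $m^{B_j}\to m^B$ uniformly.*

(iii) *Fix $A\in H$, $t_0\in[0,T)$ and $M>0$. There is a function $\omega$, with $\omega(t)\to0$ as $t\downarrow t_0$, such that*
$$\|g^B-g^A\|_{L^2(0,t)}\le\omega(t)\,\|B-A\|_{L^2(0,t)}$$
*whenever $B=A$ on $(0,t_0)$ and $\|B-A\|_{L^2(0,t)}\le M$.*

*Proof.* (i) The noise is additive and $\nabla U$ is locally Lipschitz, so there is a unique local solution, path by path. Apply Itô's formula to $U(m)$, stopped when $U(m)\ge L$. By (3) with $\lambda=|B|$, (2) and Gronwall's lemma, the bound in (7) holds for the stopped process, uniformly in $L$. The sublevel sets of $U$ are compact in $D$. So the solution is global, and the bound follows from Fatou's lemma.

The stochastic integral $\int\nabla U\cdot dW$ is therefore a martingale, which gives the identity. Finally, $g^B$ is bounded in case (P), and lies in $H$ by (2) in case (F).

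(ii) Fix a path. Then $\eta_j(t)=\int_0^t(B_j-B)m^B\,ds\to0$ uniformly. As long as $m^{B_j}$ stays in a fixed compact convex neighbourhood of the path $m^B$,
$$|m^{B_j}-m^B|(t)\le|\eta_j(t)|+\int_0^t(|B_j|+C)\,|m^{B_j}-m^B|\,ds.$$
Gronwall's lemma and continuation give the claim.

(iii) Put $y=\|B-A\|_{L^2(0,t)}$ and let $s\in(t_0,t)$.

In case (P), monotonicity of $\nabla U$ gives
$$|m^B-m^A|'\le|B|\,|m^B-m^A|+|B-A|\,|m^A|.$$
By (7), both processes have bounded $p$-th moments. Hence the $L^p$ norm of $(m^B-m^A)(s)$ is at most $C\int_{t_0}^s|B-A|$. Since $|\nabla g|\le C(1+|m|)^{p-1}$, Hölder's inequality gives the same bound for $|g^B-g^A|(s)$. So we can take $\omega(t)=C(t-t_0)$.

In case (F), let $Z$ be the stochastic exponential of $2^{-1/2}\int(B-A)m^A\cdot dW$. Since $|m^A|\le1$, it is a martingale with $\mathbb EZ_s^2\le e^{y^2/2}$. Girsanov's theorem gives
$$|g^B-g^A|^2(s)=\big|\mathbb E[(Z_s-1)g(m^A(s))]\big|^2\le C(M)\,y^2\,(|g|^2)^A(s).$$
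Take $\omega(t)^2=C(M)\int_{t_0}^t(|g|^2)^A\,ds$, which tends to zero by (2) and (7). ∎

**Lemma 2 (rigidity).** *Let $P$ be a probability measure on $H$ with finite second moment and mean $A$. Put*
$$R_t(B)=\int_0^t\big[\nu|B-A|^2+(B-A):(g^B-g^A)\big]ds.$$
*Suppose that*
$$\operatorname*{ess\,sup}_t\int|R_t|\,dP<\infty,\qquad \int R_t\,dP\le0\quad\text{for a.e. }t.\tag{8}$$
*Then $P=\delta_A$.*

*Proof.* Let $w(t)=\exp(-C_0\int_0^t|A|)$ and $\delta=\nu w(T)/4$. Define
$$R^w_t=\int_0^tw\,dR_s=w(t)R_t+\int_0^t(-w')R_s\,ds.$$
Since $w'\le0$, (8) gives $\int R^w_t\,dP\le0$ for a.e. $t$.

By (7), (3) and $h\ge-C$,
$$\int_0^tw\,(B-A):g^B\,ds=w(t)U^B(t)-U_0(a)+\int_0^tw\big(C_0|A|U^B+h^B-A:g^B\big)ds\ge-C_1,$$
where $C_1$ is independent of $B$ and $t$. Put $y=\|B-A\|_{L^2(0,t)}$. Since $g^A\in H$, Young's inequality gives $R^w_t\ge2\delta y^2-C_2$. Hence there is $M$, independent of $B$ and $t$, such that
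$$R^w_t(B)\ge\delta y^2\tag{9}$$
whenever $y\ge M$.

Let $t_0\in[0,T]$ be the largest time such that $B=A$ on $(0,t_0)$ for $P$-a.e. $B$. Suppose $t_0<T$. For such $B$ with $y\le M$, Lemma 1(iii) gives $R^w_t\ge(4\delta-\omega(t))y^2$.

So for all $t>t_0$ close to $t_0$, (9) holds for $P$-a.e. $B$. Choose such a $t$ with $\int R^w_t\,dP\le0$. Then $y=0$ almost surely, which contradicts the choice of $t_0$. ∎

## 3. Particle paths and approximate solutions

Let $\mathcal M$ be the maximal operator in $x$, and let $\mathcal M_\sigma f=(\mathcal M|f|^\sigma)^{1/\sigma}$. The next lemma is a form of the uniqueness arguments of Ambrosio [1] and Crippa–De Lellis [8]. Increments of paths on $\mathbb T^d$ are computed by lifting to $\mathbb R^d$.

**Lemma 3.** *Let $v\in L^2_tH^1_x$. Let $X$ and $N$ be continuous processes such that each $X_t$ is uniformly distributed on $\mathbb T^d$ and*
$$X_t-X_0=\int_0^tv(s,X_s)\,ds+N_t.$$
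*Then, for each $t_0$, the path $X$ is almost surely a measurable function of $(X_{t_0},N)$.*

*Proof.* Let $X,X'$ be conditionally independent copies given $(X_{t_0},N)$. For a.e. $t$, and $x,x'$ outside a null set,
$$|v(t,x)-v(t,x')|\le C\operatorname{dist}(x,x')\big(\mathcal M|\nabla v|(t,x)+\mathcal M|\nabla v|(t,x')\big).$$
Both processes have uniform marginals. So, almost surely, this inequality applies to $(X_t,X'_t)$ for a.e. $t$, and the last factor is integrable in $t$. The term $N$ cancels in $X-X'$. Gronwall's lemma, forwards and backwards from $t_0$, gives $X=X'$. Thus the conditional law of $X$ is a Dirac mass. ∎

We say that $\mu$ is *carried by* $v$ if there is a solution of $dX=v(t,X)dt+\sqrt{2\kappa}\,dW'$ with uniform marginals such that
$$\iint\varphi\langle F\rangle=\mathbb E\int_0^T\varphi(t,X_t)F^B(t)\,dt,\qquad a=X_0,\quad B(t)=\nabla v(t,X_t),\tag{10}$$
for all Borel $\varphi,F\ge0$.

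**Lemma 4.** *For every weak solution, $\mu$ is carried by $u$.*

*Proof.* We use the superposition principle [20, Theorem 2.5]. It states that a narrowly continuous curve of probability measures solving a Fokker–Planck equation, with Borel coefficients integrable against it, is the family of marginals of a solution of the corresponding martingale problem. It applies on $\mathbb T^d\times\mathbb R^d$ after embedding the torus in Euclidean space.

By (2) and (4), our drift is integrable against $\mu\,dx\,dt$. The equation then gives a narrowly continuous representative of $\mu\,dx$. We obtain a process $(X,m)$ with these marginals such that
$$dX=u\,dt+\sqrt{2\kappa}\,dW',\qquad dm=(\nabla u(t,X)m-\nabla U(m))\,dt+\sqrt2\,dW.$$
Here $W'$, $W$ and $(X_0,m(0))$ are independent.

By Lemma 3, $X$ is a function of $(X_0,W')$. Conditionally on $(X_0,W')$, the history $B\in H$ is therefore fixed, $m(0)$ has law $\mu_0(X_0;\cdot)$, and $W$ is an independent Brownian motion. Pathwise uniqueness gives $m=m^B$, and (10) follows. ∎

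**Lemma 5.** *Let $J$ be convolution with a smooth even probability density. For every $T$ and $\kappa\ge0$ there is a pair $(u,\mu)$ with the given data and the following properties, where $v=Ju$.*

- *$\partial_tu+v\cdot\nabla u-\nu\Delta u+\nabla\pi=\operatorname{div}J\tau$ and $\operatorname{div}u=0$.*
- *$\mu$ is carried by $v$, and solves the second equation of (1) with $v$ in place of $u$.*
- *The quantity (4) is bounded independently of $J$ and $\kappa$.*
- *For $\varphi$ as in (5), and with $\mathcal Cu=\nabla J(\varphi u)-\varphi\nabla Ju$,*
$$\iint\varphi(\nu|\nabla u|^2+\langle h\rangle)=\int\varphi(0)e_0+\iint\big[e(\partial_t\varphi+v\cdot\nabla\varphi)-u\cdot(\nu\nabla u-\pi I)\nabla\varphi-\tau:\mathcal Cu+\kappa E\Delta\varphi\big].\tag{11}$$

*Proof.* Given a divergence-free $\tilde u\in L^2(\Omega_T)$, put $v=J\tilde u$. Solve for $X$ with $X_0$ uniform. The marginals stay uniform because $\operatorname{div}v=0$. Define $\mu$ by (10).

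Since $\|B\|\le C_J\|\tilde u\|_2$, (7) bounds the polymer terms of (4). Itô's formula gives the Fokker–Planck equation and, applied to $\varphi(t,X_t)U^B(t)$,
$$\partial_tE+\operatorname{div}(Ev)-\kappa\Delta E+\langle h\rangle=\nabla v:\tau,\qquad E(0)=U_0.\tag{12}$$

Let $u=\mathcal T\tilde u$ be the unique solution of the momentum equation, which is now linear. On bounded sets of $\tilde u$, the function $u$ is bounded in $L^\infty L^2\cap L^2H^1$ and $\partial_tu$ is bounded in $L^2H^{-1}$. So $\mathcal T$ is compact.

If $\tilde u_j\to\tilde u$, then $X_j\to X$ uniformly and $B_j\to B$ in $H$, path by path. Lemma 1(ii) and truncation of $g$, using (2), give $\tau_j\rightharpoonup\tau$. By uniqueness for the linear problem, $\mathcal T$ is continuous.

Suppose $\tilde u=\lambda\mathcal T\tilde u$ with $0<\lambda\le1$. Then $v=\lambda Ju$, and (12) gives
$$\frac d{dt}\int\Big(\frac\lambda2|u|^2+E\Big)+\int\big(\lambda\nu|\nabla u|^2+\langle h\rangle\big)=0.$$
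This bounds $\tilde u=\lambda u$ independently of $\lambda$. Schaefer's theorem gives a fixed point. The same identity with $\lambda=1$ bounds (4). Testing the momentum equation with $\varphi u$ and adding (12) gives (11). ∎

## 4. Passing to the limit

Let $(u_n,\mu_n)$ have the given data and diffusivities $\kappa_n\to\kappa$, with (4) uniformly bounded. We allow two kinds of sequence:

- solutions from Lemma 5, with standard mollifiers $J_n$ of width tending to zero;
- weak solutions, in which case we put $J_n=\mathrm{Id}$.

Put $v_n=J_nu_n$. We pass to subsequences without comment.

### 4.1 Eulerian limits

By the Aubin–Lions lemma and interpolation, $u_n$ and $v_n$ converge to some $u$, weakly in $L^2H^1$ and strongly in $L^3(\Omega_T)\cap L^2L^{q'}$. The measures $\mu_n\,dx\,dt$ are tight on $\Omega_T\times D$, so they converge narrowly to some $\mu\,dx\,dt$.

If $F\in C(D)$ and $|F|^r\le C(1+|\nabla U|^2)$, then $\iint\langle|F|1_{|F|>L}\rangle_n\le CL^{1-r}$. Truncation therefore gives, for such $F$ and bounded continuous $\varphi\ge0$,
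$$\langle F\rangle_n\rightharpoonup\langle F\rangle\ \text{ in }L^r,\qquad \liminf\iint\varphi\langle h\rangle_n\ge\iint\varphi\langle h\rangle.\tag{13}$$
Hence $(u,\mu)$ satisfies (4) and the momentum equation. The functions $E_n,\tau_n,\pi_{2,n}$ converge weakly in $L^2L^q$, and $\pi_{1,n}$ converges strongly in $L^{3/2}$.

Suppose that the sequence comes from Lemma 5 or consists of suitable solutions. Then (11) holds with "$\le$". If $j_n$ is the kernel of $J_n$,
$$\mathcal C_nf(x)=\int(\varphi(y)-\varphi(x))\,f(y)\otimes\nabla j_n(x-y)\,dy.$$
These operators are uniformly bounded on $L^2L^{q'}$, and $\mathcal C_nf\to f\otimes\nabla\varphi$ for smooth $f$. Thus $\mathcal C_nu_n\to u\otimes\nabla\varphi$ in $L^2L^{q'}$. This is also true when $J_n=\mathrm{Id}$. So the right side of (11) tends to $\mathcal L(\varphi)$.

By Jensen's inequality, $\iint\varphi|\nabla v_n|^2\le\iint\varphi|\nabla u_n|^2+o(1)$. Hence
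$$\limsup\iint\varphi\,(\nu|\nabla v_n|^2+\langle h\rangle_n)\le\mathcal L(\varphi).\tag{14}$$
In particular the limit satisfies (5).

It suffices to test the Fokker–Planck equation with products $\varphi(t,x)F(m)$. By (13), all its terms converge except possibly the drag term. So $(u,\mu)$ is a weak solution once we prove
$$\langle F\rangle_n\nabla v_n\rightharpoonup\langle F\rangle\nabla u\qquad\text{for }F\in C_c^\infty(\mathbb R^d).\tag{15}$$

If $\kappa_n=\kappa>0$, this is easy. The functions $z_n=\langle F\rangle_n$ are uniformly bounded and have fixed initial data, and $(\partial_t-\kappa\Delta)z_n$ is bounded in $L^2H^{-1}$. So $(z_n)$ is precompact in $L^2(\Omega_T)$, and (15) follows.

**From now on $\kappa=0$.**

### 4.2 The law of the gradient history

Let $(X_n,B_n)$ be as in (10). Identify $B\in H$ with its primitive, and put
$$Y=C([0,T];\mathbb T^d)\times C([0,T];\mathbb R^{d\times d}).$$
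Let $\Pi_n$ be the law of $(X_n(0),X_n,B_n)$ on $\mathbb T^d\times Y$. We denote points of this space by $(a,\gamma,B)$.

Since the marginals are uniform,
$$\mathbb E\int_0^T\big(|v_n(t,X_n)|^2+|B_n|^2\big)dt\le C.$$
So $(\Pi_n)$ is tight, and $\Pi_n\to\Pi$ narrowly with $\int\|B\|^2d\Pi<\infty$. Under $\Pi$ we have $\gamma(0)=a$, and each $\gamma(t)$ is uniform.

For continuous $\tilde u$,
$$\int1\wedge\Big|\gamma(t)-\gamma(0)-\int_0^t\tilde u(s,\gamma(s))\,ds\Big|\,d\Pi_n\le\|v_n-\tilde u\|_{L^1}+C\sqrt{\kappa_n}.$$
Let $n\to\infty$, and then let $\tilde u\to u$ in $L^1$. This shows that $\Pi$-a.e. $\gamma$ is an integral curve of $u$. By Lemma 3, $\gamma=\gamma_a$ is a function of $a$. For each $t$, the same lemma shows that $a$ is a function of $\gamma_a(t)$.

Let $P_a$ be the conditional law of $B$ given $a$. For integrable $f(t,a,B)$, define $\overline f\in L^1(\Omega_T)$ by
$$\iint\varphi\overline f=\int\!\!\int_0^T\varphi(t,\gamma(t))\,f\,dt\,d\Pi.$$
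Conditioning on $\gamma(t)$ is the same as conditioning on $a$, so
$$\overline f(t,\gamma_a(t))=\int f(t,a,B)\,P_a(dB)\qquad\text{for a.e. }(t,a).\tag{16}$$

**Lemma 6.** *Let $F\in C_b(D)$, let $\varphi\ge0$ be continuous on $[0,T]\times\mathbb T^d$, and let $\beta$ be convex with $0\le\beta\le|\cdot|^2$. Then*
$$\langle F\rangle=\overline{F^B},\qquad \langle F\rangle_n\nabla v_n\rightharpoonup\overline{F^BB}\ \text{ in }L^2,$$
$$\liminf\iint\varphi\,\beta(\nabla v_n)\ge\iint\varphi\,\overline{\beta(B)},\qquad\limsup\iint\langle F\rangle_n^2\le\iint\overline{(F^B)^2}.$$

*Proof.* We use the lower semicontinuity theorem for Young measures [2]. If $\Pi_n\to\Pi$ narrowly with fixed first marginal, and $\Psi$ is measurable, bounded below and lower semicontinuous in the $Y$ variable, then
$$\int\Psi\,d\Pi\le\liminf\int\Psi\,d\Pi_n.$$

The same conclusion holds if $\Psi\ge-C(1+\|B\|)$ and $\Psi(a,\cdot)$ is sequentially lower semicontinuous under uniform convergence of $\gamma$ and weak convergence of $B$. To see this, apply the theorem to $\Psi+\varepsilon\|B\|^2$, extended by $+\infty$ off $H$, and let $\varepsilon\to0$.

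Take for $\Psi$ the time integrals of
$$\pm\varphi F^B,\qquad\pm\varphi F^BB_{ij},\qquad\varphi\beta(B),\qquad-(F^B)^2,$$
with $\varphi=\varphi(t,\gamma(t))$. They are admissible by Lemma 1(ii) and convexity. The four claims follow from (10), together with Jensen's inequality for the last one. ∎

The first identity extends to all Borel $F$ that are integrable against $\mu\,dx\,dt$. Taking $F=1$ in the second gives $\overline B=\nabla u$. So, for a.e. $a$, the measure $P_a$ has finite second moment and mean
$$A(t)=A_a(t):=\nabla u(t,\gamma_a(t)).$$
The next two sections verify (8) for $P=P_a$ and a.e. $a$.

## 5. The energy inequality along a trajectory

**Proposition 7.** *If (14) holds, then $P_a$ satisfies (8) for a.e. $a$.*

The proof shrinks a tube onto the trajectory. It uses an iteration over scales in the spirit of Caffarelli–Kohn–Nirenberg [7], in a frame moving with the flow as in Vasseur [21].

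*Proof.* Put $Q=\nu\overline{|B|^2}+\langle h\rangle$. This function is integrable and bounded below. By (13), (14) and Lemma 6,
$$\iint\varphi\,Q\le\mathcal L(\varphi).\tag{17}$$

**Step 1: choice of trajectory.** By (6), we can fix $b\in[4/3,2)$ with $b^*:=db/(d-b)\ge\max(4,q')$. Since $u\cdot\nabla u\in L^{5/4}(\Omega_T)$, we have $\nabla\pi_1\in L^{5/4}(\Omega_T)$.

The map $(t,a)\mapsto(t,\gamma_a(t))$ preserves Lebesgue measure. By the maximal theorem and Fubini's theorem, the following hold for a.e. $a$, with $\gamma=\gamma_a$.

- The path $\gamma$ is in $H^1(0,T)$, and $Q(t,\gamma(t))\in L^1(0,T)$.
- Evaluated at $(t,\gamma(t))$,
$$G:=\mathcal M_b(\nabla u)\in L^2(0,T),\quad \Lambda:=\mathcal M_{r_1}(E+|\tau|)\in L^r(0,T),\quad \Gamma:=\mathcal M_{6/5}(\nabla\pi_1)\in L^1(0,T).$$
- For a.e. $t$, the point $\gamma(t)$ is a Lebesgue point of $Q(t)$, an $L^q$ Lebesgue point of $E(t)$ and $S(t)$, and a point of $L^{b^*}$ differentiability of $u(t)$ [11, §6.1].
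- The point $a$ is a Lebesgue point of $U_0$ and an $L^2$ Lebesgue point of $u_0$.

Fix such an $a$. Constants may now depend on $a$.

**Step 2: the moving frame.** Let $\chi\ge0$ be smooth, radial and supported in the unit ball, with $\int\chi=1$ and $\chi\ge c$ on $\{|z|\le\frac12\}$. For $\rho=\rho_j=2^{-j}$, $j\ge2$, put
$$\chi_\rho=\rho^{-d}\chi\Big(\frac{x-\gamma(t)}\rho\Big),\qquad u_\rho(t)=\int\chi_\rho u\,dx,\qquad K_\rho(t)=\int\chi_\rho\big(\tfrac12|u-u_\rho|^2+E\big)dx.$$
Approximating $\gamma$ in $H^1$ shows that test functions $\zeta(t)\chi_\rho$ are allowed in (17) and in the momentum equation. The momentum equation shows that $u_\rho$ is absolutely continuous, with
$$u_\rho'=\int\big[u\,((u-\dot\gamma)\cdot\nabla\chi_\rho)-S\nabla\chi_\rho\big]dx.$$
Now $K_\rho=\int\chi_\rho e-\frac12|u_\rho|^2$, and $\int(u-\dot\gamma)\cdot\nabla\chi_\rho=0$. Subtracting the equation for $\frac12|u_\rho|^2$ from (17) gives, for a.e. $t$,
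$$K_\rho(t)+\int_0^t\!\!\int\chi_\rho Q\le K^0_\rho+\int_0^t\Phi_\rho\,ds,\tag{18}$$
where
$$\Phi_\rho=\int\Big[\big(\tfrac12|u-u_\rho|^2+E\big)(u-\dot\gamma)\cdot\nabla\chi_\rho-(u-u_\rho)\cdot S\nabla\chi_\rho\Big]dx.$$
Here $K_\rho^0$ is computed from the data, and $K^0_\rho\to U_0(a)$. Adding a function of $t$ to the pressure does not change $\Phi_\rho$.

**Step 3: a bound uniform in $\rho$.** Let $\|f\|_{\sigma,\ell}$ denote the $L^\sigma$ norm for normalised measure on the ball of radius $\ell$ about $\gamma(t)$. Put
$$N_j=1+\max_{2\le i\le j}\ \operatorname*{ess\,sup}_tK_{\rho_i}(t),$$
which is finite by (4). Let $\rho=\rho_{j+1}$. The lower bound on $\chi$, together with (4) for radii above $1/8$, gives
$$\|u-u_\rho\|_{2,\rho}^2+\sup_{\ell\ge\rho}\|E\|_{1,\ell}\le CN_j.$$
In case (P) we have $|\tau|\le C(1+E)$, and in case (F) we have $\theta=1$. In both cases, interpolation gives
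$$\sup_{\ell\ge\rho}\|E+|\tau|\|_{q,\ell}\le CN_j^{1-\theta}\Lambda^\theta\le CN_j^{1/2}\Lambda^\theta.$$

To estimate $\pi_2$, split $\tau$ into its parts inside and outside the ball of radius $2\rho$. Use the Calderón–Zygmund $L^q$ bound for the inner part. For the outer part, use that the gradient of the kernel is $O(|z|^{-d-1})$. This gives
$$\inf_{\lambda\in\mathbb R}\|\pi_2-\lambda\|_{q,\rho}\le C\sup_{\ell\ge\rho}\|\tau\|_{q,\ell}\le CN_j^{1/2}\Lambda^\theta.$$
Since $\dot\gamma=u(t,\gamma)$, the Sobolev–Poincaré inequality, summed over dyadic balls, gives
$$\|u-\dot\gamma\|_{b^*,\rho}+\|u-u_\rho\|_{b^*,\rho}\le C\rho G,\qquad\inf_{\lambda\in\mathbb R}\|\pi_1-\lambda\|_{2,\rho}\le C\rho\Gamma.$$

Hölder's inequality now bounds the terms of $\Phi_\rho$ as follows.

| Term | Exponents | Bound |
|---|---|---|
| cubic in $u$ | $2,\,4,\,4$ | $C\rho N_j^{1/2}G^2$ |
| viscous | $4,\,4/3$ | $CG^2$ |
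| $E$, $\tau$, $\pi_2$ | $q',\,q$ | $CN_j^{1/2}G\Lambda^\theta$ |
| $\pi_1$ | $2,\,2$ | $CN_j^{1/2}\Gamma$ |

Since $2\theta=r$,
$$|\Phi_{\rho_{j+1}}|\le CN_j^{1/2}\,(G^2+\Lambda^r+\Gamma),\tag{19}$$
and the last factor is in $L^1(0,T)$. By (18),
$$N_{j+1}\le\max\big(N_j,\;C+CN_j^{1/2}\big).$$
Hence $\sup_jN_j<\infty$. So (19) gives an integrable majorant independent of $j$.

**Step 4: the limit $\rho\to0$.** Write $x=\gamma(t)+\rho z$. For a.e. $t$, both $(u-\dot\gamma)/\rho$ and $(u-u_\rho)/\rho$ converge to $A(t)z$ in $L^{b^*}(\{|z|<1\})$. The rescaled $E$ and $S$ converge in $L^q$ to their values at $\gamma(t)$. The cubic term is $O(\rho^2)$. Since $\operatorname{tr}A=0$,
$$\Phi_\rho\to E\int Az\cdot\nabla\chi\,dz-\int Az\cdot S\nabla\chi\,dz=A:S=\nu|A|^2+A:\tau.$$
Also $K_\rho(t)\to E(t,\gamma(t))$, so this function is essentially bounded.

Apply dominated convergence and Fatou's lemma in (18). With all fields evaluated along $\gamma$, we get for a.e. $t$
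$$E(t)-U_0(a)+\int_0^t\big[\nu(\overline{|B|^2}-|A|^2)+\langle h\rangle-A:\tau\big]ds\le0.\tag{20}$$

On the other hand, (7) gives
$$R_t(B)=U^B(t)-U_0(a)+\int_0^t\big[\nu|B-A|^2+h^B-A:g^B-(B-A):g^A\big]ds.$$
By (16) and the bound on $E(t,\gamma(t))$, each term is bounded in $L^1(P_a)$, uniformly for a.e. $t$. For the term $A:g^B$, use (3) with $\lambda=|A|$. Since $P_a$ has mean $A$, the integral $\int R_t\,dP_a$ equals the left side of (20). This proves (8). ∎

## 6. FENE springs without a local energy inequality

**Proposition 8.** *In case (F), for any sequence of weak solutions as in §4, $P_a$ satisfies (8) for a.e. $a$.*

We split off a Stokes problem as in [15, 16], and truncate at slowly growing levels as in [12].

*Proof.* Let $\mathcal Sf=\nabla z$, where
$$\partial_tz-\nu\Delta z+\nabla\varpi=\operatorname{div}f,\qquad \operatorname{div}z=0,\qquad z(0)=0.$$
By maximal regularity, $\mathcal S$ is bounded on $L^\sigma(\Omega_T)$ for $1<\sigma<\infty$. We have
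$$\nabla u_n-\nabla u=\mathcal S(\tau_n-\tau)-\mathcal S(u_n\otimes u_n-u\otimes u),\tag{21}$$
and the last term tends to zero in $L^{3/2}$.

If $f_n\rightharpoonup0$ in $L^2$, then $z_n\to0$ in $L^2$ by the Aubin–Lions lemma, and $\varpi_n$ is bounded in $L^2$. Fix $0\le\varphi\in C_c^\infty(\Omega_T)$. Testing with $\varphi z_n$ gives
$$\iint\varphi\,(\nu|\mathcal Sf_n|^2+\mathcal Sf_n:f_n)\to0.\tag{22}$$

Let $g_L=g\min(1,L/|g|)$ and $\alpha_L=\iint\langle|g_L|^2\rangle$. Then $\alpha_L\uparrow\alpha:=\iint\langle|g|^2\rangle<\infty$. Choose $L_n\to\infty$ so slowly that $\iint\langle|g_{L_n}|^2\rangle_n\to\alpha$. Put $\tilde\tau_n=\langle g_{L_n}\rangle_n$.

For $L\le L_n$ we have $|g_{L_n}-g_L|^2\le|g_{L_n}|^2-|g_L|^2$. By Jensen's inequality and (2),
$$\limsup_n\|\tilde\tau_n-\langle g_L\rangle_n\|_2^2\le\alpha-\alpha_L,\qquad\|\tilde\tau_n-\tau_n\|_{3/2}^{3/2}\le CL_n^{-1/2}.\tag{23}$$

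Let $V_n=\mathcal S(\tilde\tau_n-\tau)$. Then $V_n\rightharpoonup0$ in $L^2$. By (21), $V_n-(\nabla u_n-\nabla u)\to0$ in $L^{3/2}$. By (22),
$$\iint\varphi\,(\nu|V_n|^2+V_n:\tilde\tau_n)\to0.\tag{24}$$

For fixed $L$, Lemma 6 gives
$$\iint\varphi\,V_n:\langle g_L\rangle_n\to\iint\varphi\,\big(\overline{B:g_L^B}-\nabla u:\langle g_L\rangle\big).$$
Let $L\to\infty$, using (23) and $\int\|g^B-g_L^B\|^2d\Pi\le\alpha-\alpha_L$. We obtain
$$\iint\varphi\,V_n:\tilde\tau_n\to\iint\varphi\,\big(\overline{B:g^B}-\nabla u:\tau\big).$$

For convex Lipschitz $\beta$ with $0\le\beta\le|\cdot|^2$, Lemma 6 also gives
$$\liminf\iint\varphi|V_n+\nabla u|^2\ge\liminf\iint\varphi\,\beta(\nabla u_n)\ge\iint\varphi\,\overline{\beta(B)}.$$
Let $\beta\uparrow|\cdot|^2$. Since $V_n\rightharpoonup0$,
$$\liminf\iint\varphi|V_n|^2\ge\iint\varphi\,(\overline{|B|^2}-|\nabla u|^2).$$

As $\varphi$ is arbitrary, (24) yields
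$$\nu(\overline{|B|^2}-|\nabla u|^2)+\overline{B:g^B}-\nabla u:\tau\le0\qquad\text{a.e. in }\Omega_T.$$
Evaluate this along $\gamma_a$, use (16), and integrate in time. This gives $\int R_t\,dP_a\le0$. The first condition in (8) holds because $\int(\|B\|^2+\|g^B\|^2)\,dP_a<\infty$ for a.e. $a$. ∎

## 7. Proofs of the theorems

**Proof of Theorem 2.** By Proposition 7 or 8, and Lemma 2, we have $P_a=\delta_{A_a}$ for a.e. $a$. By (16), for $F\in C_b(D)$,
$$\overline{F^BB}=\langle F\rangle\nabla u,\qquad\overline{(F^B)^2}=\langle F\rangle^2.$$
With Lemma 6, the first identity gives (15). So the limit is a weak solution.

The second identity gives $\langle F\rangle_n\to\langle F\rangle$ in $L^2$. By truncation, $\tau_n\to\tau$ in $L^1$, and hence in $L^\sigma$ for $\sigma<r$. Identity (21) holds for both classes of springs. It gives $\nabla u_n\to\nabla u$ in $L^\sigma$ for $\sigma>1$ close to $1$, and hence for all $\sigma<2$. ∎

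**Proof of Theorem 1.** Apply Lemma 5 on $(0,n)$ with a mollifier of width $1/n$. Choose a diagonal subsequence along which the limits of §4.1 exist for every $T$. The limit satisfies (4), (5) and the momentum equation.

For $\kappa>0$, (15) was proved in §4.1. For $\kappa=0$, it follows from Proposition 7 and Lemma 2 as above. So the limit is a global suitable weak solution.

It remains to prove the free-energy inequality. Since $P_a=\delta_{A_a}$, the measure $\mu(t,\gamma_a(t);\cdot)$ is the law of $m^{A_a}(t)$ for a.e. $(t,a)$. This law solves a Fokker–Planck equation on $\mathbb R^d$ with diffusion $\Delta$ and drift $\mathbf b=A_am-\nabla U$. By (7), the drift is square integrable against the law, and the second moments are bounded.

Under these conditions, and for finite initial entropy, the following is known ([5, Chapter 7], in the form proved in [13, §4.3]). The law has a density $\psi(t)\in W^{1,1}$ for a.e. $t$, its Fisher information is integrable in time, and for a.e. $t$
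$$\int\psi\log\psi\,(t)+\int_0^t\!\!\int\Big(\frac{|\nabla\psi|^2}\psi-\mathbf b\cdot\nabla\psi\Big)\le\int\psi_0\log\psi_0.$$

Integrate by parts with smooth cutoffs $\eta(U/L)$, and let $L\to\infty$. This gives $\int A_am\cdot\nabla\psi=0$ and $\int\nabla U\cdot\nabla\psi=-\int\psi\Delta U$. Therefore
$$\int\Big(\frac{|\nabla\psi|^2}\psi-\mathbf b\cdot\nabla\psi\Big)=\int\frac{|\nabla\psi+\psi\nabla U|^2}\psi-\int h\psi.$$

Now integrate the entropy inequality over $a$. This is allowed because $\langle h\rangle\in L^1(\Omega_T)$ and $\int\psi\log\psi\ge-\int U\psi-\log\int_De^{-U}$. Add the global energy inequality, which is (5) with $\varphi$ independent of $x$. The terms in $h$ cancel, and the stated inequality follows. ∎
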